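\documentclass[aip,jmp,amsmath,amssymb,preprint]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gb}{\bar g}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Convergence of the linked cluster expansion up to the critical point
in weakly coupled $\phi^4_4$ theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linked cluster expansion of weakly coupled $\phi^4$ theory on $\mathbb{Z}^4$
is proven to converge up to the critical hopping parameter $\kappa_c$. The free
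energy, the correlation functions and the effective potential continue
analytically across the circle $|\kappa|=\kappa_c$ away from $\pm\kappa_c$. The
$l$-th coefficient of the susceptibility is asymptotic to a multiple of
$\kappa_c^{-l}(\log l)^{1/3}$, and the Fisher zeros near $\kappa_c$ are
determined. The proof solves the untruncated functional renormalization group
equation at complex $\kappa$, using non-perturbative bounds to close its
hierarchy.
\end{abstract}

\maketitle

\section{Introduction}

The linked cluster (or hopping) expansion is a standard route to the critical
behavior of a lattice field theory. For four-dimensional $\phi^4$ theory, with
action
\begin{equation}\label{action}
S[\sigma]=\sum_x\Big(4\sigma_x^2+\frac{g}{4!}\sigma_x^4\Big)
-\kappa\sum_{\langle xy\rangle}\sigma_x\sigma_y\,,
\end{equation}
it is the Taylor expansion in the nearest neighbor coupling $\kappa$. The field is
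normalized so that the free theory is critical at $\kappa=1$. Graph rules for the
coefficients were given by Wortis \cite{Wortis} for the free energy functional $W$,
and by Banerjee and Niedermaier \cite{BN} for its Legendre transform $\Gamma$. The
latter work, our starting point, uses the expansion to solve the flow equation
\cite{Wetterich}
\begin{equation}\label{FRG}
\partial_t\Gamma_t=\tfrac12\Tr\big\{\partial_tR_t\,[\Gamma_t^{(2)}+R_t]^{-1}\big\}
\end{equation}
as a formal series, and leaves its convergence open.

Reading off critical behavior from such a series, as in the solution of
(\ref{action}) by L\"uscher and Weisz \cite{LW}, takes much more than a nonzero
radius of convergence. The radius has to \emph{be} the critical point $\kappa_c$,
and the singularity there has to govern the large orders. In practice the first
property is inferred from the signs of the coefficients that have been computed
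\cite{Reisz}. To our knowledge neither has been proven for a non-Gaussian scalar
spin model on $\mathbb{Z}^D$ with $D\geq3$.

Tree graph bounds give convergence in a small disc \cite{PR}. For the Ising model,
analyticity is known in some neighborhood of the real high temperature interval
\cite{Ott}. For small $g$ the critical behavior of (\ref{action}) is known from the
renormalization group analyses \cite{GK,FMRS,HT,BBS}, which approach $\kappa_c$
along the real axis and do not exclude complex singularities nearer to the origin.
Closest to our purpose is the work of Brydges and Imbrie \cite{BI}, who control a
complex sector at the critical point of a hierarchical self-avoiding walk. Here we
prove both properties for (\ref{action}) at small $g$.

Let $\cZ_N(\kappa,H)=e^{W}=\int e^{-S+H\cdot\sigma}d\sigma$ on the torus
$\Lambda=(\mathbb{Z}/L^N\mathbb{Z})^4$. Let $\kappa_c$ be the supremum of the
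$\kappa\geq0$ at which the susceptibility stays bounded as $N\to\infty$. We write
$W^{(m)}$ and $\Gamma^{(m)}$ for the connected and the vertex functions at zero
field, in momentum space and infinite volume. The susceptibility is
$\chi=W^{(2)}(0)$. The renormalized coupling is $g_R=\Gamma^{(4)}(0)/Z_R^2$, where
$\Gamma^{(2)}(p)=\chi^{-1}+Z_R|p|^2+\ldots$. Then:

\begin{theorem}\label{main}
Let $\pi/2<\alpha<3\pi/4$. There are an even $L$ and $\eta,g_*>0$ such that for
$0<g<g_*$ one has $\kappa_c=1+O(g)$, and the following holds in
\[
\cU=\{\kappa\neq\pm\kappa_c:\ |\kappa|<\kappa_c+\eta,\
|\arg(\kappa_c-\kappa)|<\alpha,\ |\arg(\kappa_c+\kappa)|<\alpha\}.
\]
\begin{itemize}
\item[(a)] For each compact subset of $\cU$ there is a $\rho>0$ such that
$\cZ_N(\kappa,H)\neq0$ on it, for $\|H\|_\infty\leq\rho$ and all large $N$. The free
energy density and all connected functions converge to holomorphic functions on
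$\cU$. The connected functions have finite spatial moments of all orders.
\item[(b)] $\chi$ has no zeros in $\cU$. The effective potential $U_\kappa(\varphi)$
is holomorphic near $\cU\times\{0\}$, and all momentum derivatives of all
$\Gamma^{(m)}$ at $p=0$ are holomorphic in $\cU$.
\item[(c)] $\chi$ stays bounded as $\kappa\to-\kappa_c$ in $\cU$. There is an
$\mathcal{A}>0$ such that, as $\tau=1-\kappa/\kappa_c\to0$ in $\cU$,
\begin{equation}\label{asym}
\chi\sim\mathcal{A}\,\tau^{-1}(\log\tau^{-1})^{1/3},\qquad
g_R\sim\frac{32\pi^2}{3\log\tau^{-1}}\,.
\end{equation}
\item[(d)] The linked cluster expansions of the quantities in (a) and (b) converge
for $|\kappa|\leq r$, for every $r<\kappa_c$ (that of $U_\kappa(\varphi)$ for
$|\varphi|\leq\rho_r$, with some $\rho_r>0$). The series
$\chi=\sum_l\chi_l\kappa^l$ has radius of convergence exactly $\kappa_c$, and
\begin{equation}\label{coeff}
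\chi_l\sim\mathcal{A}\,\kappa_c^{-l}(\log l)^{1/3},\qquad l\to\infty\,.
\end{equation}
\end{itemize}
\end{theorem}

For real $\tau$ the logarithms in (\ref{asym}) go back to \cite{HT,BBS}, whose
results we do not use. The limiting angle $3\pi/4$ is the one singled out by the
zeros of the partition function.

\begin{theorem}\label{zeros}
For $L$ and $g$ as above there is a $c_F>0$ such that the zeros of
$y\mapsto\cZ_N(\kappa_c-c_FL^{-2N}N^{-1/6}y,\,0)$ converge, locally in $\mathbb{C}$
and with multiplicity, to those of $\Psi(y)=\int_{\mathbb{R}}e^{-x^4-yx^2}dx$.
\end{theorem}

Up to a factor without zeros, $\Psi$ is the parabolic cylinder function
$U(0,y/\sqrt2)$. Its zeros form two strings that approach the rays
$\arg y=\pm3\pi/4$, see \cite{DLMF}. This confirms the impact angle $\pi/4$
predicted in \cite{IPZ} and the scaling law predicted in \cite{KL}. For finite size
scaling at real parameters see \cite{MPS,Park}.

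At complex $\kappa$ there are no correlation inequalities, and the mass that has to
be put into the Gaussian is complex. Our proof divides the work between two flows.
A polymer renormalization group with complex covariances gives crude bounds on the
vertex functions and involves no perturbation theory. These bounds close the
hierarchy (\ref{FRG}), which then determines the running couplings precisely enough
to continue the first flow. The polymer representation, the operator $\Loc$ and the
large field weights are adapted from \cite{Brydges,BS}. The power counting follows
\cite{Polchinski}, and the use of nested parameter sets follows \cite{GK}.

Section II sets up norms and covariances. The crude bounds are derived in Section
III, and (\ref{FRG}) is solved in Section IV. Both theorems are proven in Section V.
Appendices A and B contain the proofs of two lemmas on Gaussian integrals.

\section{Fields and complex covariances}

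\subsection{Basics}

Fix $\theta\in(0,\pi/8)$ with $\alpha-2\theta<\pi/2$, and put
\[
\omega=e^{2i\theta},\qquad
\delta_0=\tfrac1{10}\min\{\cos4\theta,\cos(\alpha-2\theta)\}.
\]
Further constants are chosen in the order $L$ (large), $\delta$ (small), $A$
(large), $t_0$ (large), $\eta$ (small), $g_*$ (small). A generic constant $C_0$
depends only on $\alpha$ and $\theta$, and $C_L$ also on $L$. Constants $C,c$ and
those in $O(\cdot)$ may depend on everything chosen before $g_*$, but not on $g$,
$N$ or the scale.

Let $\lambda(p)=\sum_a4\sin^2(p_a/2)$ be the symbol of $-\Delta$. The quadratic part
of $S$ has symbol $8(1-\kappa)+\kappa\lambda$. With $k=k_t=e^{-t}$ we define a
regulator and a reference coupling by
\[
R_t=k^2\varrho(\lambda/k^2),\qquad
\gb_t=\big(g^{-1}+b\max\{t,0\}\big)^{-1},\qquad b=\frac3{16\pi^2}\,.
\]
Here $\varrho\geq0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

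We identify $V=(u,v,z)\in\mathbb{C}^3$ with the function
\[
V(X,\phi)=\sum_{x\in X}\Big(\frac{u}{4!\,\omega^2}\phi_x^4
+\frac1{2\omega}\phi_x\big((v-z\Delta)\phi\big)_x\Big).
\]
For a complex symmetric matrix $\sC$ with $\re\sC>0$, let $\E_\sC$ be the normalized
integral over $\zeta\in\mathbb{R}^\Lambda$ with weight
$\exp(-\frac12\zeta\cdot\sC^{-1}\zeta)$. Its Fourier transform shows that it has the
usual marginal, factorization and convolution properties.

Add $\frac12\sigma\cdot R\sigma$ to $S$, and take any $Z,\mu\in\mathbb{C}$ for which
$D=(Z\lambda+\mu+R)^{-1}$ obeys $\re\omega D>0$. Since $4\theta<\pi/2$, we may
rotate each contour to $e^{-i\theta}\mathbb{R}$ and then translate it. This gives
\begin{equation}\label{split}
\cZ_N=\mathcal{N}e^{\frac12H\cdot DH}\,
\E_{\omega D}\,e^{-V_1(\Lambda,\,e^{i\theta}DH+\zeta)},\qquad
V_1=\big(g,\,8(1-\kappa)-\mu,\,\kappa-Z\big),
\end{equation}
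where $\mathcal{N}\neq0$ is a Gaussian normalization. The left hand side does not
depend on $Z$ and $\mu$, so these can be readjusted freely.

For $j\geq1$ pave the lattice by cubes of side $L^j$, called $j$-blocks. A
\emph{polymer} $X$ is a union of blocks, and $|X|$ is their number. Only $|\Lambda|$
counts sites. Blocks that touch, even at a corner, count as connected. A connected
polymer is \emph{small} if $|X|\leq16$. We write $\bar X$ for the smallest
$(j+1)$-polymer containing $X$, and $X^+$ for the sites within $\ell^\infty$ distance
$2$ of $X$. There is an absolute $\eta_0>0$ such that, for $L\geq17$,
\begin{equation}\label{large}
|X|\geq(1+\eta_0)|\bar X|\quad\text{if $X$ is connected and not small};
\end{equation}
see Section 6 of \cite{Brydges} or Appendix C of \cite{BS}.

Put $\eps_j=\gb_{j\log L}^{1/4}$ and $h_j=L^{-j}/\eps_j$. With $\nabla^r$ ranging over
all products of $r$ forward or backward differences, define
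\[
\|\phi\|_{j,X}=h_j^{-1}\max_{x\in X^+}\max_{0\leq r\leq4}L^{jr}|\nabla^r\phi_x|,
\qquad \cG_j(X,\phi)=\exp\sum_{B\subset X}[\phi]_{j,B}^2\,,
\]
where $[\phi]_{j,B}$ is $\|\phi\|_{j,B}$ with the maximum restricted to $r\geq2$. The
index $j$ is often dropped. If $X\subset U$ and $U$ is a $(j+1)$-polymer, then
\begin{equation}\label{scaling}
\|\phi\|_{j,X}\leq2L^{-1}\|\phi\|_{j+1,U},\qquad
\cG_j(U,\phi)^{8}\leq\cG_{j+1}(U,\phi).
\end{equation}
The second bound holds because $[\phi]_{j,B}\leq2L^{-3}[\phi]_{j+1,\bar B}$.

Couplings are measured by
$\|V\|_j=\max\{\eps_j^{-4}|u|,\eps_j^{-2}L^{2j}|v|,\eps_j^{-2}|z|\}$. For $n=3,4$ let
\[
\cD_j^n=\{V:\ |\eps_j^{-4}u-1|,\ \eps_j^{-2}L^{2j+2}|v|,\ \eps_j^{-2}|z|\leq n\delta_0\}.
\]

\begin{lemma}\label{stab}
Let $V\in\cD_j^4$ and $i\in\{j,j+1\}$. Let $B$ be an $i$-block and let $B'\subset B$
omit at most a fraction $16L^{-4}$ of its sites. If $\|\im\phi\|_{i,B}\leq2$, then
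\[
(1+\|\phi\|_{i,B})^8\,|e^{-V(B',\phi)}|\leq C_0\,\cG_i(B,\phi)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $y^2=L^{-4i}\sum_{x\in B'}|\phi_x/h_i|^2$. The field differs from an affine
function by at most $C_0[\phi]$ in norm. The norm of an affine function is controlled
by its mean square over $B$, and hence over $B'$ when $L$ is large. Thus
$\|\phi\|\leq C_0(y+[\phi])$. From $\re(u/\omega^2)\geq6\delta_0\eps_j^4$ we get
$\re V(B')\geq C_0^{-1}y^4-C_0(1+y^2+y[\phi])$. The two bounds imply the claim.
\end{proof}

Write $I^X=e^{-V(X)}$. Differentiating along a segment we obtain, for
$\|\im\phi\|_B,\|\im\zeta\|_B\leq1$,
\begin{equation}\label{dI}
|I^B(\phi+\zeta)-I^B(\phi)|\leq C_0\|\zeta\|_B\,\cG(B,\phi)\,\cG(B,\zeta).
\end{equation}

\subsection{Admissible covariances}

All covariances are convolutions with the symmetries of the lattice. The total
variation of $\E_{\omega D}$ grows exponentially with the number of sites, whereas we
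can only afford a constant per block. We therefore split $\omega D$ into pieces whose
imaginary parts decay faster in momentum than their real parts.

Let $\Upsilon_j^M=L^{2j}(1+L^{2j}\lambda)^{-M}$. We call $\sC$ \emph{$j$-admissible},
with constant $\mathsf{K}$, if its symbol obeys
\[
\mathsf{K}^{-1}\Upsilon_j^{10}\leq\re\hat\sC\leq\mathsf{K}\Upsilon_j^{10},\qquad
|\im\hat\sC|\leq\mathsf{K}\Upsilon_j^{13}.
\]
We call it \emph{$j$-terminal} if in addition, on $\mathbb{Z}^4$ and for all
$\beta,r,M$,
\begin{equation}\label{term}
|\partial_p^\beta\hat\sC|\leq C_\beta L^{j(2+|\beta|)},\qquad
|\nabla^r\sC(x)|\leq C_{r,M}L^{-j(2+r)}(L^j/|x|)^{M}\quad(|x|\geq L^j).
\end{equation}

\begin{lemma}\label{gauss}
Let $\sC$ be $j$-admissible. There is a $c_1=c_1(\mathsf{K})$ such that, for every
polymer $X$ and every $F$ depending only on $\zeta|_{X^+}$,
\[
|\E_\sC F|\leq c_1^{|X|}\sup_{\zeta\in\mathbb{R}^\Lambda}|F(\zeta)|
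\exp\Big(-\frac1{c_1\eps_j^2}\sum_{B\subset X}\|\zeta\|_B^2\Big).
\]
\end{lemma}

Let $j(t)$ be the largest $j$ with $k^2L^{2j}\leq\delta$. We take $t_0$ so large that
$j(t_0)\geq2$. For $t\geq t_0$ we say that $(Z,\mu,R)$ is \emph{allowed at $t$} if
$|Z-1|\leq\delta_0$, $|\mu|\leq k^2/2$, and
\begin{equation}\label{allowed}
\text{either}\quad R=R_t,\qquad\text{or}\quad R=0\ \text{ and }\
\re(\mu/\omega)\geq\delta_0k^2/10 .
\end{equation}
Since $\re(Z/\omega)\geq0.6$, both cases imply
\begin{equation}\label{sector}
\re\big[(Z\lambda+\mu+R)/\omega\big]\geq C_0^{-1}(\lambda+k^2).
\end{equation}

\begin{lemma}\label{decomp}
Let $|Z-1|\leq\delta_0$. There are covariances $\sC_i$, depending only on $Z$ and
$\mu$ and defined whenever $|\mu|L^{2i}\leq\delta$, with the following properties.
\begin{itemize}
\item[(a)] $\sC_i$ is $i$-admissible with constant $C_L$, and has range at most
$L^{i+1}/2$.
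\item[(b)] If $(Z,\mu,R)$ is allowed at $t$ and $j=j(t)$, then
$\omega D-\sum_{i<j}\sC_i$ is $j$-terminal, with constants that depend only on
$\alpha,\theta,L,\delta$.
\end{itemize}
\end{lemma}

\section{A priori bounds on the vertex functions}

\subsection{One renormalization step}

An \emph{activity} at scale $j$ assigns to each connected polymer a function
$K(X,\phi)$ of $\phi|_{X^+}$, holomorphic for $\|\im\phi\|_X<1$. Set
\[
\|K\|_j=\sup_XA^{|X|}\sup_{\|\im\phi\|_X<1}\frac{|K(X,\phi)|}{\cG(X,\phi)},\qquad
I\circ K=\sum_YI^{\Lambda\setminus Y}\prod_{X}K(X),
\]
where $Y$ runs over all polymers and $X$ over the components of $Y$.

Let $\mathsf{s}_x=(-1)^{x_1+\ldots+x_4}$. A lattice symmetry $T$ that preserves the
paving acts by $\phi\mapsto\pm\phi\circ T$, with the sign that leaves $\mathsf{s}$
fixed. We require $K$ to be covariant under this action, but not to be even. This
leaves room for a staggered background, which we need at $-\kappa_c$. As $L$ is even,
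a reflection through the center of a block carries the sign $-$.

\begin{proposition}\label{step}
For every large enough constant $c_*$ and all small $g$ the following holds. Let
$j\leq N-2$, $V\in\cD_j^3$ and $\|K\|_j\leq c_*\eps_j$. Then there are
$e_j\in\mathbb{C}$, $V_+$, and an activity $K_+$ at scale $j+1$, with
\begin{gather*}
\E_{\sC_j}(I\circ K)(\phi+\zeta)=e^{e_j|\Lambda|}(I_+\circ K_+)(\phi),\\
\|K_+\|_{j+1}\leq c_*\eps_{j+1},\qquad \|V_+-V\|_j+L^{4j}|e_j|\leq C\eps_j .
\end{gather*}
They are given by local formulas which are independent of $N$, holomorphic in the
data, and commute with $\phi\mapsto-\phi$.
\end{proposition}

\begin{proof}
\emph{Step 1: local parts.} Call $F$ \emph{irrelevant} if
$F(\epsilon P(\epsilon\,\cdot))=O(\epsilon^5)$ as $\epsilon\to0$, for every polynomial
$P$ on $\mathbb{R}^4$. This does not depend on the choice of origin. With centered
differences $\partial^\beta$, consider the monomials
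\[
1,\quad \partial^\beta\phi\ (|\beta|\leq3),\quad\partial^\beta(\phi^2)\ (|\beta|\leq2),
\quad\phi\,\partial^\beta\phi\ (|\beta|=2),\quad\partial^\beta(\phi^3)\ (|\beta|\leq1),
\quad\phi^4 .
\]
Let $X$ be small, $B\subset X$, and let $F$ be holomorphic and bounded by $M$ on
$\|\phi\|_X<1$. There is a unique linear combination $\Loc_BF$ of the sums of these
monomials over $B$ such that $F-\Loc_BF$ is irrelevant, and
\begin{equation}\label{loc}
|\Loc_BF|\leq C_0M(1+\|\phi\|_B)^4 .
\end{equation}
To see this, insert $\phi_x=h_j\epsilon P(\epsilon x/L^j)$ with the origin in $B$. By
Cauchy's estimate, the terms of $F$ of order at most $4$ in $\epsilon$ are polynomials
in the derivatives of $P$ at $0$, with coefficients at most $C_0M$. The leading terms
of the rescaled block averages of the monomials are a basis for such polynomials.
Matching coefficients is thus a triangular system, uniformly invertible in $j$.

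Put $J(X,B)=|X|^{-1}\Loc_B(K(X)/I^X)$ for small $X$, and
\[
J_X=\sum_{B\subset X}J(X,B),\qquad J^B=\sum_{X\supset B}J(X,B).
\]
By uniqueness, $J^B$ is invariant under the symmetries of $B$. An invariant term that
is odd in $\phi$ would need a derivative in each of the four directions, so there is
none. Hence
\[
J^B=e_jL^{4j}-\delta V(B)+y\sum_{x\in B}\Delta(\phi^2)_x ,
\]
with $\delta V$ of the same form as $V$. The last sum equals $\sum_{B'}f(B,B')$, where
$f(B,B')=-f(B',B)$ is the sum of $\phi_{x'}^2-\phi_x^2$ over the bonds from $B$ to an
adjacent block $B'$. We subtract $yf(B,B')$ from $J(B\cup B',B)$. This removes the $y$
term and changes no $J_X$. By (\ref{loc}),
\[
|J(X,B)|\leq C_0\|K\|(1+\|\phi\|_B)^4,\qquad
|J_X|\leq C_0\|K\|A^{-|X|}(1+\|\phi\|_X)^4 .
\]
Set $V_+=V+\delta V$. Then $\delta V$ and $e_j$ obey the stated bound, and
$V+s\,\delta V\in\cD_j^4$ for $0\leq s\leq1$.

\emph{Step 2: definition of $K_+$.} Let $\tilde I^B=I^Be^{J^B}$, evaluated at $\phi$.
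Then
\begin{gather*}
I^B(\phi+\zeta)=\tilde I^B+F_0(B)+\sum_{X\supset B}F_1(X,B),\qquad
F_1(X,B)=-\tilde I^BJ(X,B),\\
F_0(B)=I^B(\phi+\zeta)-I^B(\phi)+\tilde I^B\big(e^{-J^B}-1+J^B\big).
\end{gather*}
Insert this into $(I\circ K)(\phi+\zeta)$ and expand. In each term, every block
carries either $\tilde I^B$ or one of the \emph{objects} $K(X,\phi+\zeta)$, $F_0(B)$,
$F_1(X,B)$. We assign to these the supports $X$, $B$, $X$, and sort the terms by the
closure $U$ of the union of all supports.

The constraints on the objects do not couple different components of $U$. By the
finite range, neither does the expectation. This gives the stated identity, with
\[
K_+(U)=e^{-e_jL^{4j+4}|U|}\sum\ \tilde I^{\,U'}\,\E_{\sC_j}\prod(\text{objects}).
\]
The sum is over the terms with closure $U$, and $U'$ consists of the $j$-blocks of $U$
that carry $\tilde I$. There are at most $C_L^{|U|}$ terms. From now on
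$\|\im\phi\|_{j+1,U}<1$.

\emph{Step 3: a bound for every term.} By Lemma \ref{stab} and (\ref{dI}),
\begin{align*}
|K(X,\phi+\zeta)|&\leq\|K\|A^{-|X|}\cG(X,\phi)^2\cG(X,\zeta)^2,\\
|F_0(B)|&\leq C_0(\|\zeta\|_B+\|K\|^2)\,\cG(B,\phi)\,\cG(B,\zeta),\\
|F_1(X,B)|&\leq C_0\|K\|\,\cG(B,\phi),\qquad|\tilde I^B|\leq C_0\,\cG(B,\phi).
\end{align*}
We apply Lemma \ref{gauss}, which turns $\|\zeta\|_B$ into $C_L\eps_j$, and then
(\ref{scaling}). A term is at most $C_L^{|U|}\cG_{j+1}(U,\phi)$ times a factor
$\|K\|A^{-|X|}$, $\eps_j$ or $\|K\|$, respectively, for each of its objects.

Consider the contributions to $\|K_+\|_{j+1}$. Terms with a single object $F_0$ give at
most $C_LA\eps_j$. Terms with a single $K(X)$, $X$ not small, give at most
$\sup_U(C_LA^{-\eta_0})^{|U|}\|K\|\leq\|K\|/8$, by (\ref{large}) and the choice of $A$.
The factor of any object with support $X$ is at most $C\eps_jA^{-(1+\eta_0)|\bar X|}$.
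So the terms with two or more objects give $O(\eps_j^2)$.

\emph{Step 4: contraction.} The remaining terms add up to
\[
\sum_{X\ \rm small,\ \bar X=U}\tilde I^{\,U\setminus X}
\big[\E_{\sC_j}K(X,\phi+\zeta)-\tilde I^XJ_X\big].
\]
Since $\|\im\phi\|_{j,X}\leq\frac12$, Cauchy's estimate gives
\[
|K(X,\phi+\zeta)-K(X,\phi)|\leq C_0\|K\|\,\|\zeta\|_X\,\cG(X,\phi)^3\cG(X,\zeta)^3 .
\]
Up to a contribution $O(\eps_j^2)$ we may therefore replace the bracket by
$F=K(X)-I^XJ_X$. This function is irrelevant, and $|F|\leq M\cG_j(X)$ with
$M=C_0\|K\|A^{-|X|}$.

Let $s=\|\phi\|_{j+1,U}$. Let $\phi_0,\ldots,\phi_3$ be the homogeneous parts of the
cubic Newton polynomial of $\phi$ at a point of $X$, and let $\phi_4$ be the remainder.
Summing fourth differences along paths in $X^+$ bounds $\phi_4$, and one finds
$\|\phi_r\|_{j,X}\leq C_0sL^{-1-r}$ for all $r\leq4$. So the function
$\epsilon\mapsto F(\sum_r\epsilon^{r+1}\phi_r)$ is holomorphic and bounded by $C_0M$
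for $|\epsilon|\leq L/(C_0(1+s))$. It vanishes to fifth order at $0$. If the radius
exceeds $1$, Schwarz's lemma yields
\[
|F(\phi)|\leq C_0ML^{-5}(1+s)^5\,\cG_j(X,\phi),
\]
and otherwise this bound is trivial.

Lemma \ref{stab} with $i=j+1$ gives
$(1+s)^5|\tilde I^{\,U\setminus X}|\leq C_0\cG_{j+1}(U)^{1/4}$. There are at most
$C_0L^4$ sets $X$, and $|X|\geq|U|$. The contribution is thus at most
$C_0L^{-1}\|K\|\leq\|K\|/8$. Altogether
\[
\|K_+\|_{j+1}\leq\tfrac14\|K\|_j+C_LA\eps_j+O(\eps_j^2),
\]
which is at most $c_*\eps_{j+1}$ if $c_*\geq4C_LA$ and $g$ is small.
\end{proof}

\subsection{The last integration}

\begin{proposition}\label{last}
Let $V\in\cD_j^3$, $\|K\|_j\leq c_*\eps_j$ and $0\leq\varsigma\leq1$, and let $\sC$ be
$j$-terminal. Suppose that $K=0$, or that $A$ is large in terms of the constants of
$\sC$. Then, for small $g$, $N\geq N_0(j)$ and $\|\phi\|_\Lambda<\frac12$,
\[
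\E_\sC(I\circ K)(\phi+\varsigma\zeta)=\exp\Big(-V(\Lambda,\phi)+\sum_Y\Phi(Y,\phi)\Big).
\]
Here $\Phi(Y)$ is a function of $\phi|_{Y^+}$, holomorphic for $\|\phi\|_Y<\frac12$,
which converges as $N\to\infty$. For every $M$ and every block $B$,
\begin{equation}\label{Phi}
\sum_{Y\supset B}(1+L^{-j}\diam Y)^M\sup_\phi|\Phi(Y,\phi)|\leq C_M\eps_j .
\end{equation}
If $K=0$ the bound holds with an extra factor $\varsigma$.
\end{proposition}

\begin{proof}
Split $\sC=\sC'+\sC''$ by a smooth symmetric cutoff in $x$, so that $\sC'$ has range
$rL^j$ and $\sC''(x)=0$ for $|x|\leq rL^j/2$. By (\ref{term}),
$|\partial^\beta\hat\sC''|\leq C_{\beta,M}r^{-M}L^{j|\beta|}\Upsilon_j^M$ for all
$\beta,M$. For large $r$, $\sC'$ is therefore admissible with constant $2\mathsf{K}$.
Derivatives of $1/\hat\sC$ and $1/\hat\sC'$ grow at most polynomially in $L^j|p|$.
Hence $q=\sC'^{-1}-\sC^{-1}=\sC''\sC'^{-1}\sC^{-1}$ obeys
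\[
|q(x)|\leq C_Mr^{-M}L^{-6j}(1+L^{-j}|x|)^{-M}.
\]
We have $\E_\sC F=\E_{\sC'}[e^{\zeta\cdot q\zeta/2}F]/\E_{\sC'}[e^{\zeta\cdot q\zeta/2}]$.

Write $\frac12\zeta\cdot q\zeta=\sum q_{BB'}$ as a sum over unordered pairs of blocks.
Then $|q_{BB'}|\leq\gamma_{BB'}^2\eps_j^{-2}(\|\zeta\|_B^2+\|\zeta\|_{B'}^2)$, where
$\gamma_{BB'}\leq C_Mr^{-M}(1+L^{-j}{\rm dist}(B,B'))^{-M}$. It follows that
\[
|e^{q_{BB'}}-1|\leq\gamma_{BB'}
\exp\big(2\gamma_{BB'}\eps_j^{-2}(\|\zeta\|_B^2+\|\zeta\|_{B'}^2)\big).
\]

Divide the numerator by $I^\Lambda(\phi)$ and expand it in the objects
\[
e^{q_{BB'}}-1,\qquad \frac{I^B(\phi+\varsigma\zeta)}{I^B(\phi)}-1,\qquad
\frac{K(X,\phi+\varsigma\zeta)}{I^X(\phi)}\,.
\]
Link two objects if their supports are within distance $2rL^j$. The expectation
factorizes over the linked families $\pi$, which thus form a hard core gas. By Lemma
\ref{gauss} and (\ref{dI}), the activity of $\pi$ is bounded by $\prod_{o\in\pi}w(o)$,
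where $w(o)$ is $C\gamma_{BB'}$, $C\varsigma\eps_j$ and $c_*\eps_j(C'/A)^{|X|}$,
respectively. Here $C'$ does not depend on $A$ or $r$.

Let $\bar w$ be $w$ with $\eps_j$ replaced by a constant $\eps_*$ and $\varsigma$ by
$1$, and let $|o|$ be the number of blocks in the support of $o$. Taking first $A$
large, then $r$ large, then $\eps_*$ small, we achieve
\begin{equation}\label{KP}
\sum_{o\supset B}\bar w(o)e^{2|o|}\leq\tfrac12(7r)^{-4}.
\end{equation}
Put $\|\pi\|=\sum_{o\in\pi}|o|$. Summing over spanning trees from the leaves inward
gives $\sum_{\pi'}e^{\|\pi'\|}\prod_{o\in\pi'}\bar w(o)\leq\|\pi\|$, where $\pi'$ runs
over the families linked to $\pi$. This is the Koteck\'y--Preiss condition \cite{KP}.
It implies that the Mayer series of the logarithm converges absolutely, also with the
majorants as activities, and that the clusters linked to $\pi$ contribute at most
$\|\pi\|$.

Clusters made of pair objects alone cancel against the denominator. Every other
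cluster gains a factor $\eps_j/\eps_*$ over its majorant, and also a factor
$\varsigma$ if $K=0$. Let $\Phi(Y)$ be the sum of those with support $Y$. This proves
(\ref{Phi}) for $M=0$. For general $M$ multiply $\bar w(o)$ by
$(1+\epsilon(3r+L^{-j}\diam o))^M$. If $\epsilon=\epsilon(M)$ is small, this at most
doubles the left side of (\ref{KP}), which suffices. Finally, a given cluster depends
on $N$ only through the periodization of $q$.
\end{proof}

\subsection{Vertex functions}

In the presence of a regulator we put $G=W^{(2)}$ and $\Gamma^{(2)}=G^{-1}-R$. Let
$p_*$ be a large absolute constant.

\begin{proposition}\label{apriori}
Let $(Z,\mu,R)$ be allowed at $t$, and $j=j(t)$. Iterate Proposition \ref{step} from
$V_1$ in (\ref{split}) and $K_1=0$, and suppose that $V_i\in\cD_i^3$ for all $i\leq j$.
Then $\cZ_N\neq0$ for $N\geq N_0(j)$ and $\|H\|_\infty\leq\rho_j$. The connected
functions converge as $N\to\infty$, together with all their spatial moments. For
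momenta $|p_i|\leq p_*k$ and $|\beta|\leq3$,
\begin{align}
\partial^\beta\big[\Gamma^{(2)}-\mu-v_j-(Z+z_j)\lambda\big]
&=O(\gb_t^{3/4}k^{2-|\beta|}),\qquad
\Gamma^{(4)}-u_j=O(\gb_t^{5/4}),\label{match}\\
\partial^\beta G=O(k^{-2-|\beta|}),\qquad
\partial^\beta\Gamma^{(m)}&=O(\gb_t^{m/4}k^{4-m-|\beta|}),\quad4\leq m\leq12.\label{crude}
\end{align}
\end{proposition}

\begin{proof}
By (\ref{split}), Lemma \ref{decomp} and the last two propositions,
\[
W={\rm const}+\tfrac12H\cdot DH-V_j(\Lambda,e^{i\theta}DH)+\sum_Y\Phi(Y,e^{i\theta}DH).
\]
With (\ref{Phi}) this proves the first two claims. It also gives
\[
G=D-D^2(v_j+z_j\lambda+\mathcal{E}_2),\qquad
W^{(m)}=-(u_j\delta_{m4}+\mathcal{E}_m)\prod_iD(p_i)\quad(m\geq4).
\]
By translation invariance, $\mathcal{E}_m$ is, up to a phase,
\[
L^{-4j}\sum_{Y\supset B}|Y|^{-1}\,\Phi^{(m)}(Y,0)[e^{ip_1x},\ldots,e^{ip_mx}].
\]
With the origin in $B$ and $|p|=O(k)$ one has
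$\|x^\beta e^{ipx}\|_Y\leq Ch_j^{-1}(L^j+\diam Y)^{|\beta|}$. Cauchy's estimate and
(\ref{Phi}) then give $\partial^\beta\mathcal{E}_m=O(\eps_j^{m+1}k^{4-m-|\beta|})$.
Further, $\partial^\beta D=O(k^{-2-|\beta|})$ and $v_j+z_j\lambda=O(\eps_j^2k^2)$. For
$m\geq4$, $\Gamma^{(m)}$ is a finite sum over trees, whose lines are $G$ and whose
vertices are amputated connected functions with at least four legs. The bounds follow.
\end{proof}

For $t\leq t_0$ and $8|\kappa-1|\leq k_{t_0}^2/2$ no renormalization step is needed.
Take $(Z,\mu)=(\kappa,8(1-\kappa))$. Then $\omega D=\varsigma^2\sC$ with
$\varsigma=e^{t-t_0}$, and $\sC$ is $1$-terminal uniformly in $t$. Proposition
\ref{last} with $K=0$ gives (\ref{crude}) at all momenta, with $k$ replaced by $1$. It
also shows that $G$ and $G^2\partial_tR_t$ are $O(e^{2t})$ with their momentum
derivatives, and that the vertex functions tend to those of $S$ as $t\to-\infty$.

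\section{The flow equation at complex hopping parameter}

\subsection{Closing the hierarchy}

We say that $\kappa$ is \emph{controlled up to $T\geq t_0$} if
$8|\kappa-1|\leq k_{t_0}^2/2$ and if, for each $t\in(t_0,T]$, Proposition
\ref{apriori} applies with $R=R_t$ and some $Z,\mu$. The running couplings are then
defined by
\[
\Gamma_t^{(2)}(p)=\mu_t+Z_t|p|^2+O(|p|^4),\qquad g_t=\Gamma_t^{(4)}(0).
\]
They do not depend on the choice of $Z,\mu$. On open sets of controlled points they
are holomorphic in $\kappa$, because the connected functions are bounded limits of
holomorphic functions. A dot denotes $\partial_t$, and
\[
\Pi_n=-\int\frac{d^4q}{(2\pi)^4}\,\frac{\dot R_t}{(Z_t\lambda+\mu_t+R_t)^{n}}\,.
\]

\begin{lemma}\label{flow}
Let $\kappa$ be controlled up to $T$. Then $g_{t_0}=g+O(g^2)$,
$Z_{t_0}=\kappa+O(g^2)$, $\mu_{t_0}=8(1-\kappa)+O(g)$, and for $t_0\leq t\leq T$
\begin{gather}
\dot Z_t=O(\gb_t^2),\qquad\dot\mu_t=\tfrac12g_t\Pi_2+O(\gb_t^2k^2),\qquad
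\dot g_t=-3g_t^2\Pi_3+O(\gb_t^3),\label{ode}\\
Z_t^2/g_t=\kappa^2/g+bt+O\big(1+\log(g/\gb_t)\big).\label{run}
\end{gather}
In particular $|Z_t-1|\leq\delta_0$, $|g_t/\gb_t-1|\leq\delta_0$, and
\begin{equation}\label{drift}
|Z_s-Z_t|+k_s^{-2}|\mu_s-\mu_t|\leq C\gb_s,\qquad t_0\leq s\leq t\leq T.
\end{equation}
\end{lemma}

\begin{proof}
In finite volume $\dot W=-\frac12\sum_{x,y}\dot R_{xy}(W_{xy}+W_xW_y)$. The resulting
equations for the connected functions pass to the limit $N\to\infty$ in integrated
form. The Taylor coefficients of (\ref{FRG}) are algebraic consequences of them, valid
as long as $G\neq0$ at the momenta that occur.

Thus $\dot\Gamma^{(m)}$ is a finite sum of one-loop graphs. Each has $n\geq1$ vertices
$\Gamma^{(m_i+2)}$, with $m_i\geq2$ even and $\sum m_i=m$. One line is
$\tilde G=-G^2\dot R$ and the others are $G$. The first two equations read
\begin{align}
\dot\Gamma^{(2)}(p)&=\tfrac12\int_q\tilde G(q)\,\Gamma^{(4)}(p,-p,q,-q),\label{h2}\\
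\dot g_t&=\tfrac12\int_q\tilde G(q)\,\Gamma^{(6)}(0,0,0,0,q,-q)
-3\int_q\tilde G(q)G(q)\,\Gamma^{(4)}(0,0,q,-q)^2.\label{h4}
\end{align}
The loop momentum obeys $|q|\leq3k$. So each use of the hierarchy reduces the range of
external momenta by a fixed factor. We use it a fixed number of times, and this
determines $p_*$.

Say that an $m$-point function has \emph{order $a$} if its derivatives with
$|\beta|\leq3$ are $O(\gb_t^ak^{4-m-|\beta|})$. The order of a graph is the sum of the
orders of its vertices. Suppose that $\dot\Gamma^{(m)}$ has order $a$ and that
$m+|\beta|>4$. Integrating from $t=-\infty$ shows that
$\partial^\beta(\Gamma^{(m)}-S^{(m)})$ obeys the bound of order $a$. Indeed, the times
before $t_0$ contribute $O(g^a)$, and the rest of the integral is dominated by its upper
end.

By (\ref{crude}), $\dot\Gamma^{(m)}$ has order $(m+2)/4$ for $m\leq10$. Hence
$\Gamma^{(10)}$ has order $3$. Now every graph for $\dot\Gamma^{(8)}$ has order $3$, and
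so has $\Gamma^{(8)}$. Since $\Gamma^{(6)}$ has order $2$ from the first round, every
graph for $\dot\Gamma^{(6)}$ has order $3$, and so has $\Gamma^{(6)}$.

As $\dot\Gamma^{(4)}$ has order $2$, we get
$\partial^\beta\Gamma^{(4)}=O(\gb_t^2k^{-|\beta|})$ for $\beta\neq0$. Then (\ref{h2})
gives $\partial^\beta\dot\Gamma^{(2)}=O(\gb_t^2k^{2-|\beta|})$ for $\beta\neq0$. This
bounds $\dot Z_t$ and, after integration, the third derivatives of
$\Gamma^{(2)}-\kappa\lambda$. Also
$|Z_t-\kappa|k^2\leq Cg^2(1+t)k^2\leq C\gb_t^2$. For momenta $O(k)$ we conclude
\[
\Gamma^{(2)}=\mu_t+Z_t\lambda+O(\gb_t^2k^2),\qquad\Gamma^{(4)}=g_t+O(\gb_t^2),\qquad
\Gamma^{(6)}=O(\gb_t^3k^{-2}).
\]
Inserting this into (\ref{h2}) and (\ref{h4}) proves (\ref{ode}). The values at $t_0$
follow from the same bounds for $t\leq t_0$. Since $\Pi_2=O(k^2)$, (\ref{drift})
follows as well.

In $\Pi_3$ replace $\lambda$ by $|q|^2$ and $\mu_t$ by $0$. The error is
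$O(k^2+|\mu_t|k^{-2})$. The radial integral becomes that of a total derivative, with
value $1/(16\pi^2Z_t^2)$. By (\ref{match}), $|\mu_t|\leq k^2$, so (\ref{drift}) gives
$|\mu_s|k_s^{-2}\leq e^{-2(t-s)}+C\gb_s$. As long as $|g_s|\geq\gb_s/2$ we thus have
\[
\partial_s(Z_s^2/g_s)=b+O\big(\gb_s+e^{-2s}+e^{-2(t-s)}\big).
\]
This integrates to (\ref{run}). It implies $|g_t/\gb_t-1|\leq C_0|\kappa-1|+Cg$, which
is at most $\delta_0$ for large $t_0$ and small $g$. By continuity the proviso on $g_s$
holds throughout.
\end{proof}

\subsection{Continuation of the flow}

The next lemma feeds this information back into Section III.

\begin{lemma}\label{cont}
Let $\kappa$ be controlled up to $T$ and $j=j(T)$. Take $Z=Z_T$ and any $\mu$ with
$|\mu|\leq k_T^2/2$ and $L^{2j+2}|\mu-\mu_T|\leq\delta_0\eps_j^2$. Then, for all
$i\leq j$,
\begin{equation}\label{inner}
|\eps_i^{-4}u_i-1|\leq2\delta_0,\qquad L^{2i}|v_i+\mu-\mu_T|+|z_i|\leq C\eps_i^3 .
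\end{equation}
If $|\mu_T|\leq k_{T+1}^2/2$, then $\kappa$ is controlled up to $T+1$.
\end{lemma}

\begin{proof}
By Lemma \ref{flow}, $v_1+\mu-\mu_T$ and $z_1$ are $O(g)$. For the bounded number of
scales $i\leq j(t_0)$, (\ref{inner}) therefore follows from Proposition \ref{step}.

Let $j(t_0)<i\leq j$ and assume (\ref{inner}) below $i$. Proposition \ref{step} gives
$V_i\in\cD_i^3$. Choose $s\in(t_0,T]$ with $j(s)=i$. Then $(Z,\mu,R_s)$ is allowed at
$s$, and (\ref{match}) reads
\[
u_i=g_s+O(\eps_i^5),\qquad z_i=Z_s-Z_T+O(\eps_i^3),\qquad
v_i+\mu=\mu_s+O(\eps_i^3L^{-2i}).
\]
By Lemma \ref{flow} this is (\ref{inner}) at $i$. Its constant does not depend on the
one assumed at the earlier scales, so the induction closes.

For the last claim take $\mu=\mu_T$. One more step gives $V_{j+1}\in\cD_{j+1}^3$. For
$T<t\leq T+1$ the triple $(Z_T,\mu_T,R_t)$ is allowed, and $j(t)\leq j+1$.
\end{proof}

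\subsection{The critical point}

From now on $T\in t_0+\mathbb{N}_0$. Limits $T\to\infty$ are taken at fixed $g$.

\begin{lemma}\label{crit}
There are a real $\kappa_*=1+O(g)$ and open sets $\Omega_T\ni\kappa_*$ with the
following properties.
\begin{itemize}
\item[(a)] Every $\kappa\in\Omega_T$ is controlled up to $T$, and $|\mu_T|<k_T^2/4$.
\item[(b)] Let $y_T=8(\gb_T/g)^{1/3}(\kappa_*-\kappa)$. If $|y_T|\leq k_T^2/8$, then
$\kappa\in\Omega_T$ and $|\mu_T-y_T|\leq\delta_0|y_T|+C\gb_Tk_T^2$.
\item[(c)] There are $a,Z_*>0$ such that, uniformly in $\Omega_T$ as $T\to\infty$,
\[
Z_T\to Z_*,\quad Tg_T\to Z_*^2/b,\quad
\mu_T=(a+o(1))\,T^{-1/3}(\kappa_*-\kappa)+O(k_T^2/T).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We construct $\Omega_T$ so that $\mu_T$ maps it biholomorphically onto
$|\mu|<k_T^2/4$, and call the inverse $\kappa_T$. For $T=t_0$ this follows from
$\mu_{t_0}=8(1-\kappa)+O(g)$ and Rouch\'e's theorem. Given $\kappa_T$, let
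$|\mu|<k_{T+1}^2/2$. By Lemma \ref{cont}, $\kappa_T(\mu)$ is controlled up to $T+1$, and
$\mu_{T+1}(\kappa_T(\mu))=\mu+O(\gb_Tk_T^2)$ by (\ref{drift}). Rouch\'e's theorem gives
$\Omega_{T+1}\subset\kappa_T(|\mu|<k_{T+1}^2/3)$. This proves (a).

Let a prime denote $d/d\kappa$ and put $n_T=k_T^{-2}|\mu_T'|$. Cauchy's estimate in the
variable $\mu_T$ shows that a holomorphic $F$ on $\kappa_T(|\mu|<k_{T+1}^2/2)$ obeys
\begin{equation}\label{cauchy}
|F'|\leq Cn_T\sup|F|\quad\text{on }\Omega_{T+1}.
\end{equation}
Let $T\leq t\leq T+1$. With $F=\mu_t-\mu_T$ we get $\mu_t'=\mu_T'(1+O(\gb_t))$. Hence
$n_{T+1}\geq en_T$ and $n_T\geq ce^T$. With $F=\dot g_t$ and $F=\dot Z_t$, and after
summing over the earlier intervals, we get $g_t'=O(\gb_t^2n_T)$ and
$Z_t'=1+O(\gb_t^2n_T)$.

Now differentiate the equation for $\dot\mu_t$ in (\ref{ode}). We use
$\partial\Pi_2/\partial\mu_t=-2\Pi_3$, and (\ref{cauchy}) for the remainder. The result
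is
\begin{equation}\label{third}
\frac{\dot\mu_t'}{\mu_t'}=-g_t\Pi_3+O(\gb_t^2+ge^{-t})
=\frac{\dot g_t}{3g_t}+O(\gb_t^2+ge^{-t}).
\end{equation}
The error has integral $O(g)$, and $\mu_{t_0}'=-8+O(g)$. On $\Omega_T$ we therefore have
$\mu_T'=-8(g_T/g)^{1/3}(1+O(g))$, and so
\begin{equation}\label{inverse}
\frac{d\kappa_T}{d\mu}=-\tfrac18(g/\gb_T)^{1/3}(1+\vartheta),\qquad
|\vartheta|\leq\delta_0/2 .
\end{equation}

Thus the $\Omega_T$ shrink to a point $\kappa_*$. It is real, since $\mu_T$ commutes with
complex conjugation and each $\Omega_T$ is therefore symmetric. By (\ref{drift}),
$\mu_T(\kappa_*)=O(\gb_Tk_T^2)$. For $T=t_0$ this gives $\kappa_*=1+O(g)$. Integrating
(\ref{inverse}) along segments, and using Rouch\'e's theorem on $|\mu|=k_T^2/5$, gives
(b).

By (\ref{drift}) and (\ref{third}), $Z_T$ and $\log(-\mu_T'g_T^{-1/3})$ differ from their
values at a fixed time $s$ by $O(\gb_s+e^{-s})$. Those values are continuous and real at
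$\kappa_*$. So both quantities converge to real constants, uniformly in $\Omega_T$.
Together with (\ref{run}) this gives (c).
\end{proof}

\section{Convergence, large orders, and zeros}

\subsection{Proof of Theorem \ref{main}}

We define $\cU$ with $\kappa_*$ in place of $\kappa_c$ and show along the way that the
two agree. Let $r_0=k_{t_0}^2/64$.

\emph{Near $\kappa_*$.} Let $0<|\kappa_*-\kappa|\leq r_0$. By complex conjugation we may
assume $0\leq\arg(\kappa_*-\kappa)\leq\alpha$. Let $T$ be maximal with
$|y_T|\leq k_T^2/8$. Then $|y_T|\geq k_T^2/60$ and $|\arg(y_T/\omega)|\leq\alpha-2\theta$.
By Lemma \ref{crit}(b),
\[
\re(\mu_T/\omega)\geq8\delta_0|y_T|\geq\delta_0k_T^2/10 .
\]
So $(Z_T,\mu_T,0)$ is allowed at $T$. By Lemma \ref{cont}, Proposition \ref{apriori}
applies to the model \emph{without} regulator. It shows that $\cZ_N\neq0$ and that the
connected functions converge. Moreover, (\ref{match}) and (\ref{inner}), together with
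(\ref{match}) for $R=R_T$, give
\[
\chi^{-1}=\mu_T\big(1+O(\gb_T^{3/4})\big),\qquad Z_R=Z_T+O(\gb_T^{3/4}),\qquad
\Gamma^{(4)}(0)=g_T+O(\gb_T^{5/4}).
\]
In particular $\chi\neq0$. As $\kappa\to\kappa_*$ we have
$2T\sim\log|\kappa_*-\kappa|^{-1}$, so Lemma \ref{crit}(c) yields (\ref{asym}).

\emph{Near $-\kappa_*$.} The substitution $\sigma\mapsto\mathsf{s}\sigma$ gives
$\cZ_N(-\kappa,H)=\cZ_N(\kappa,\mathsf{s}H)$, which transfers the absence of zeros and the
convergence. It remains to estimate $\chi(-\kappa)$, with $\kappa$, $T$, $Z=Z_T$,
$\mu=\mu_T$ as above and $j=j(T)$. By (\ref{split}),
\[
\chi(-\kappa)=\frac1{16Z+\mu}+\frac{\omega f''(0)}{(16Z+\mu)^2},\qquad
f(\psi)=\lim_N\frac1{|\Lambda|}\log\E_{\omega D}\,e^{-V_1(\Lambda,\psi\mathsf{s}+\zeta)}.
\]
For $|\psi|\leq1$ we have $e^{-V_1(\Lambda,\phi+\psi\mathsf{s})}=I_1\circ K_1$, where
$K_1(X)=\prod_{B\subset X}(I_1^B(\phi+\psi\mathsf{s})-I_1^B(\phi))$. This activity is
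covariant, and $\|K_1\|_1\leq C_LA\eps_1\leq c_*\eps_1$ by (\ref{dI}). The resulting
$V_i(\psi)$ and $e_i(\psi)$ are even in $\psi$.

We claim that $V_i(\psi)\in\cD_i^3$ for $|\psi|\leq L^{-3i/2}$ and $i\leq j$. Assume this
below $i$. Schwarz's lemma for the even functions $V_{l+1}-V_l$ gives, for
$|\psi|\leq L^{-3i/2}$,
\[
\|V_i(\psi)-V_i(0)\|_i\leq\sum_{l<i}C\eps_l\,L^{-3(i-l)}(2L^2)^{i-l}\leq C\eps_i .
\]
With (\ref{inner}) the claim follows. Propositions \ref{step} and \ref{last} now express
$f$ as a sum over $i\leq j$ of functions bounded by $C\eps_iL^{-4i}$ on
$|\psi|\leq L^{-3i/2}$. Hence $|f''(0)|\leq C\sum_i\eps_iL^{-i}=O(g^{1/4})$. So
$\chi(-\kappa)$ is bounded and bounded away from zero.

\emph{Away from $\pm\kappa_*$.} If $\eta$ and $g$ are small in terms of $r_0$, the
remaining points of $\cU$ obey $|\re\kappa|\leq1-c$. The symbol $8-\kappa(8-\lambda)$ then
has real part at least $8c$, so its inverse $D$ is $1$-terminal. We use (\ref{split})
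without rotation ($\theta=0$) and Proposition \ref{last} with $V=(g,0,0)$ and $K=0$. As in
Proposition \ref{apriori}, this gives $\cZ_N\neq0$, the convergence of the connected
functions, and $\chi=D(0)+O(g^{3/4})\neq0$.

\emph{Conclusion.} On a compact subset of $\cU$ the time $T$ is bounded, so $N_0$ and
$\rho$ can be chosen uniformly. As $\cU$ is star shaped, $|\Lambda|^{-1}\log\cZ_N$ is
holomorphic in $\kappa$ and in a small constant $H$. Its real part is bounded above. Its
Taylor coefficients at $\kappa=0$ are those of the linked cluster expansion as soon as
$L^N$ exceeds the order. By the theorems of Borel--Carath\'eodory and Vitali it
converges. This proves (a).

For real $\kappa\in[0,\kappa_*)$ the susceptibility is finite, and it diverges as
$\kappa\uparrow\kappa_*$. In finite volume it increases with $\kappa\geq0$, by Griffiths'
second inequality. Hence $\kappa_*=\kappa_c$, and (c) is proven.

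Since $\chi\neq0$, the implicit function theorem gives the claim on $U_\kappa$, and the
tree formula gives that on $\Gamma^{(m)}$. This proves (b). The convergence in (d) follows
because $\cU$ contains the disc $|\kappa|<\kappa_c$.

Finally we use the transfer theorem with two singularities, Theorems VI.3--VI.5 of
\cite{FS}. It states that if a function is holomorphic in a domain of the shape of $\cU$,
is bounded at $-\kappa_c$, and is asymptotic to $\tau^{-1}(\log\tau^{-1})^{1/3}$ at
$\kappa_c$, then its $l$-th coefficient is asymptotic to $\kappa_c^{-l}(\log l)^{1/3}$.
This is (\ref{coeff}).\qed

\subsection{Proof of Theorem \ref{zeros}}

Let $\kappa=\kappa_c-c_FL^{-2N}N^{-1/6}y$ with $y$ in a fixed disc. Choose $T$ with
$j=j(T)=N-j_1$, where $j_1\geq2$ is independent of $N$. For large $N$ we have
$\kappa\in\Omega_T$, and $T\sim N\log L$. Put $\tilde g=Z_*^2/(bN\log L)$. By Lemma
\ref{crit}(c) there is a $c_F>0$, independent of $j_1$, for which
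\[
g_T=\tilde g\,(1+o(1)),\qquad\mu_T=(y+o(1))(\tilde g/6)^{1/2}L^{-2N}.
\]

Take $Z=Z_T$ and $\mu=(\tilde g/6)^{1/2}L^{-2N}$. If $j_1$ is large in terms of the disc,
Lemma \ref{cont} applies. Up to a factor that is holomorphic in $y$ and has no zeros,
$\cZ_N$ equals $\E_\sC(I_j\circ K_j)(\zeta)$, where
$\sC=\omega(Z\lambda+\mu)^{-1}-\sum_{i<j}\sC_i$.

The nonzero momenta of the torus have $\lambda\geq L^{-2N}\gg\mu$. By (\ref{rest}) below,
$\hat\sC$ obeys the admissibility bounds there, with a constant depending on $j_1$. So
$\zeta$ is the sum of a field $\zeta'$ with an admissible covariance and an independent
constant field $\varphi$ of variance $(1+o(1))\,\omega/(\mu|\Lambda|)$.

The number of blocks is bounded, and $\cG$ does not depend on constant fields. Lemma
\ref{gauss} and (\ref{dI}) thus show that, uniformly in real $\varphi$,
\[
\E\,(I_j\circ K_j)(\varphi+\zeta')=e^{-V_j(\Lambda,\varphi)}+o(1).
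\]
Substitute $\varphi=(24/(\tilde g|\Lambda|))^{1/4}x$. The Gaussian weight becomes
$\exp(-(1+o(1))x^2/\omega)$, which is uniformly integrable. By (\ref{match}) and
(\ref{inner}), $V_j(\Lambda,\varphi)\to x^4/\omega^2+(y-1)x^2/\omega$. The $x$ integral
therefore converges, uniformly in $y$, to
\[
\int_{\mathbb{R}}e^{-x^4/\omega^2-yx^2/\omega}dx=e^{i\theta}\Psi(y).
\]
Hurwitz's theorem completes the proof.\qed

\section{Conclusions}

For weakly coupled $\phi^4_4$ theory the linked cluster expansion converges in the whole
symmetric phase, and its large orders determine both the critical point and the
logarithmic correction. By (\ref{coeff}) the coefficients $\chi_l$ are eventually positive
and $\chi_l/\chi_{l+1}\to\kappa_c$, which justifies the ratio method for this model. For
small constant mean fields, the graph rules of \cite{BN} produce a series that converges on
any given disc of radius less than $\kappa_c$. Along the way the vertex functions of
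(\ref{FRG}) were controlled at low momenta, without truncation, on the entire critical
trajectory.

The proof needs $g$ to be small. We have also not treated mean fields that are large or
vary rapidly, and Theorem \ref{zeros} concerns tori of side $L^N$ only. The extension to
arbitrary coupling, including the Ising limit, and to $D=3$ remains open.

\appendix

\section{Complex Gaussian integrals}

\begin{proof}[Proof of Lemma \ref{gauss}]
Constants here depend only on $\mathsf{K}$. Write $\sC=\mathsf{A}+i\mathsf{B}$ and
$\zeta=\mathsf{A}^{1/2}\xi$. Let $\mathsf{P}$ be the orthogonal projection onto
$\mathsf{A}^{1/2}\mathbb{R}^{X^+}$. Then $F$ depends only on $\mathsf{P}\xi$, which has
covariance $1+i\mathsf{T}$ with
\[
\mathsf{T}=\mathsf{P}\mathsf{A}^{-1/2}\mathsf{B}\mathsf{A}^{-1/2}\mathsf{P},\qquad
\|\mathsf{T}\|\leq\mathsf{K}^2 .
\]
Diagonalize the real symmetric matrix $\mathsf{T}$ and take the modulus of the density.
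This gives
\[
|\E_\sC F|\leq\det(1+\mathsf{T}^2)^{1/4}\,\E'|F|,
\]
where $\E'$ is the real Gaussian measure with covariance
$\mathsf{A}^{1/2}(1+\mathsf{T}^2)\mathsf{A}^{1/2}\leq C\Upsilon_j^{10}$.

The determinant factor is at most $e^{\Tr|\mathsf{T}|}$. Let $\xi'$ be a real Gaussian field
with covariance $\Upsilon_j^{13}$. Since $\pm\mathsf{B}\leq\mathsf{K}\Upsilon_j^{13}$, we have
$\Tr|\mathsf{T}|\leq\mathsf{K}\,\E\|\mathsf{P}\mathsf{A}^{-1/2}\xi'\|_2^2$. The vector
$\mathsf{P}\mathsf{A}^{-1/2}\xi'$ depends only on $\xi'|_{X^+}$. We may thus replace $\xi'$ by
$f\xi'$, where $f=1$ on $X^+$, $f$ is smooth on the scale $L^j$, and $f$ is supported within
distance $L^j$ of $X$. As $\E|\nabla^r\xi'_x|^2\leq CL^{-2j(1+r)}$ for $r\leq10$,
\[
\Tr|\mathsf{T}|\leq CL^{-2j}\,\E\big\langle f\xi',(1-L^{2j}\Delta)^{10}f\xi'\big\rangle
\leq C|X| .
\]

The Sobolev inequality in four dimensions gives
\[
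\eps_j^{-2}\sum_{B\subset X}\|\zeta\|_B^2\leq
CL^{-2j}\sum_{{\rm dist}(x,X)\leq L^j}\ \sum_{r\leq7}L^{2jr}|\nabla^r\zeta_x|^2 .
\]
Relative to the covariance of $\E'$, this quadratic form has norm at most $C$ and trace at
most $C|X|$. A small multiple of it therefore has exponential moment at most $2^{|X|}$.
\end{proof}

\section{Decomposition of the covariance}

\begin{proof}[Proof of Lemma \ref{decomp}]
We obtain finite range from polynomials in $\lambda$, as in \cite{Bauerschmidt}. Write
$\lambda=32\sin^2\vartheta$ with $0\leq\vartheta\leq\pi/4$. With $n=L^{j-1}$ let
\[
P_j(\lambda)=\Big(\frac{\sin n\vartheta}{n\sin\vartheta}\Big)^{26},\qquad
Q_j=n^2\Big(\frac{1-P_j}{n^2\lambda}\Big)^{10}.
\]
These are polynomials in $\lambda$ of degree at most $130n$, and $P_1=1$, $Q_1=0$. From
$|\sin Lx|\leq L|\sin x|$ we get $0\leq P_{j+1}\leq P_j\leq C_0(1+n^2\lambda)^{-13}$. For
$j\geq2$, $Q_j$ is bounded above and below by absolute multiples of
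$n^2(1+n^2\lambda)^{-10}$. Put $m^2=\mu/Z$ and
\[
w_j=\frac\omega Z\,\frac{1-P_j(\lambda)/P_j(-m^2)}{\lambda+m^2}-a_0Q_j,\qquad
\hat\sC_j=w_{j+1}-w_j ,
\]
with a small $a_0>0$. Then $w_1=0$, and $\hat\sC_j$ is a polynomial in $\lambda$ of degree at
most $130L^j\leq L^{j+1}/2$. This gives the range.

(a) For $m=0$,
\[
\hat\sC_j=\frac\omega Z\,\frac{P_j-P_{j+1}}\lambda+a_0(Q_j-Q_{j+1}).
\]
The first term has nonnegative real part and modulus at most $C_L\Upsilon_j^{13}$. The second
is real. If $j\geq2$ and $n^2\lambda\geq1$, then $Q_{j+1}\leq Q_j/2$ for large $L$, so the
second term supplies the lower bound. Otherwise $(P_j-P_{j+1})/\lambda\geq n^2/C_0$, and the
first term supplies it once $a_0$ is small in terms of $L$.

As a function of $m^2$, $\hat\sC_j-a_0(Q_j-Q_{j+1})$ is holomorphic and bounded by
$C_L\Upsilon_j^{13}$ on a disc $|m^2|L^{2j}\leq1/C_0$. For small $\lambda L^{2j}$ this follows
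from the maximum principle in $\lambda$. So a mass with $|\mu|L^{2j}\leq\delta$ changes
$\hat\sC_j$ by at most $C_L\delta\,\Upsilon_j^{13}$, which preserves admissibility for small
$\delta$.

(b) The covariance in question is $\omega D-w_j$. Note that $|w_j|\leq C_LL^{2j}$ and
$\delta L^{-2}<k^2L^{2j}\leq\delta$. For $\lambda\leq2k^2$, (\ref{sector}) gives
$\re\omega D\geq k^{-2}/C_0$, which dominates $w_j$ when $\delta$ is small. For
$\lambda\geq2k^2$ the regulator vanishes, and wherever $R=0$
\begin{equation}\label{rest}
\omega D-w_j=\frac{\omega P_j(\lambda)}{(Z\lambda+\mu)P_j(-m^2)}+a_0Q_j .
\end{equation}
The first term is $O(\Upsilon_j^{13})$. It has nonnegative real part, by (\ref{sector}) and
$P_j(-m^2)=1+O(\delta)$. This proves admissibility.

By (\ref{sector}), $|\partial^\beta D|\leq C_\beta(k+|p|)^{-2-|\beta|}$. Together with
Bernstein's inequality for the trigonometric polynomial $w_j$, this gives the first bound in
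(\ref{term}). The kernel of $w_j$ vanishes for $|x|>L^j/2$, and integration by parts in the
Fourier integral of $D$ gives the second.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Wortis} M.~Wortis, Linked cluster expansion, in: {\it Phase Transitions and Critical
Phenomena}, Vol.~3, eds.~C.~Domb and M.~Green, Academic Press, 1974.

\bibitem{BN} R.~Banerjee and M.~Niedermaier, Graph rules for the linked cluster expansion of the
Legendre effective action, J.\ Math.\ Phys.\ {\bf 60} (2019) 013504.

\bibitem{Wetterich} C.~Wetterich, Exact evolution equation for the effective potential,
Phys.\ Lett.\ {\bf B301} (1993) 90.

\bibitem{LW} M.~L\"uscher and P.~Weisz, Scaling laws and triviality bounds in the lattice
$\phi^4$ theory I, Nucl.\ Phys.\ {\bf B290} (1987) 25; Application of the linked cluster
expansion to the $n$-component $\phi^4$ theory, Nucl.\ Phys.\ {\bf B300} (1988) 325.

\bibitem{Reisz} T.~Reisz, Advanced linked cluster expansion. Scalar fields at finite
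temperature, arXiv:hep-lat/9505023.

\bibitem{PR} A.~Pordt and T.~Reisz, Linked cluster expansions beyond nearest neighbor
interactions: convergence and graph classes, Int.\ J.\ Mod.\ Phys.\ {\bf A12} (1997) 3739.

\bibitem{Ott} S.~Ott, Weak mixing and analyticity of the pressure in the Ising model,
Commun.\ Math.\ Phys.\ {\bf 377} (2020) 675.

\bibitem{GK} K.~Gaw\c{e}dzki and A.~Kupiainen, Massless lattice $\varphi^4_4$ theory: rigorous
control of a renormalizable asymptotically free model, Commun.\ Math.\ Phys.\ {\bf 99} (1985)
197.

\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, and R.~S\'en\'eor, Construction and Borel
summability of infrared $\Phi^4_4$ by a phase space expansion, Commun.\ Math.\ Phys.\ {\bf 109}
(1987) 437.

\bibitem{HT} T.~Hara and H.~Tasaki, A rigorous control of logarithmic corrections in
four-dimensional $\varphi^4$ spin systems II, J.\ Stat.\ Phys.\ {\bf 47} (1987) 99.

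\bibitem{BBS} R.~Bauerschmidt, D.~Brydges, and G.~Slade, Scaling limits and critical behaviour of
the 4-dimensional $n$-component $|\varphi|^4$ spin model, J.\ Stat.\ Phys.\ {\bf 157} (2014) 692.

\bibitem{BI} D.~Brydges and J.~Imbrie, End-to-end distance from the Green's function for a
hierarchical self-avoiding walk in four dimensions, Commun.\ Math.\ Phys.\ {\bf 239} (2003) 523;
Green's function for a hierarchical self-avoiding walk in four dimensions, ibid.\ 549.

\bibitem{DLMF} {\it NIST Digital Library of Mathematical Functions}, \S12.5 and \S12.11.

\bibitem{IPZ} C.~Itzykson, R.~Pearson, and J.-B.~Zuber, Distribution of zeros in Ising and gauge
models, Nucl.\ Phys.\ {\bf B220} (1983) 415.

\bibitem{KL} R.~Kenna and C.~Lang, Renormalization group analysis of finite-size scaling in the
$\Phi^4_4$ model, arXiv:hep-lat/9210009.

\bibitem{MPS} E.~Michta, J.~Park, and G.~Slade, Boundary conditions and universal finite-size
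scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher, arXiv:2306.00896.

\bibitem{Park} J.~Park, Torus scaling limits and the plateau of the critical weakly coupled
$|\varphi|^4$ model in $d\geq4$, arXiv:2511.06321.

\bibitem{Brydges} D.~Brydges, Lectures on the renormalisation group, in: {\it Statistical
Mechanics}, IAS/Park City Math.\ Ser.\ {\bf 16}, AMS, 2009.

\bibitem{BS} D.~Brydges and G.~Slade, A renormalisation group method. V. A single renormalisation
group step, J.\ Stat.\ Phys.\ {\bf 159} (2015) 589.

\bibitem{Polchinski} J.~Polchinski, Renormalization and effective Lagrangians, Nucl.\ Phys.\
{\bf B231} (1984) 269.

\bibitem{KP} R.~Koteck\'y and D.~Preiss, Cluster expansion for abstract polymer models,
Commun.\ Math.\ Phys.\ {\bf 103} (1986) 491; D.~Ueltschi, Cluster expansions and correlation
functions, Moscow Math.\ J.\ {\bf 4} (2004) 511.

\bibitem{FS} P.~Flajolet and R.~Sedgewick, {\it Analytic Combinatorics}, Cambridge UP, 2009.

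\bibitem{Bauerschmidt} R.~Bauerschmidt, A simple method for finite range decomposition of
quadratic forms and Gaussian fields, Probab.\ Theory Relat.\ Fields {\bf 157} (2013) 817.

\end{thebibliography}

\end{document}
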